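\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Y}{\mathbb Y}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\p}{\partial}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}

\title[Nonexistence of Violently Unstable Fronts]
{Nonexistence of Compressible Vortex Sheets and Shock Fronts under Violent Instability}
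\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nonlinear free boundary problem is studied near a planar discontinuity whose Lopatinskii determinant has a root with positive real part. We prove that it has in general no solution. There is an integer $k$ such that a generic compactly supported perturbation, of class $C^\infty$ or of any Gevrey class of index larger than one, launches no piecewise $H^k$ solution on any time interval. This holds for symmetrizable hyperbolic systems, for shocks and for characteristic fronts, with no assumption on the multiplicities of the characteristics or of the roots. For the barotropic Euler equations $k=7$ works for every planar vortex sheet in three dimensions, and for every two-dimensional one with Mach number below $\sqrt2$. The proof uses the upper triangularization of Chen, Hu and Wang, which puts the outgoing mode into a closed equation. Away from the roots, this equation yields a conditional stability estimate that is unaffected by the poles of the system. At the roots, it yields a constraint on the initial data which generic data violate.
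\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the existence of compressible vortex sheets, and of other discontinuity fronts, in the regime where they are violently unstable. The basic example comes from the barotropic Euler equations in $\R^d$, $d=2,3$:
\begin{equation}\label{euler}
\begin{cases}
\p_t\rho+\operatorname{div}(\rho u)=0,\\
\p_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=0,
\end{cases}
\end{equation}
where $\rho$ is the density, $u$ is the velocity, and the pressure $p(\rho)$ is smooth with $p'>0$. A planar vortex sheet is the solution $\rho=\bar\rho$, $u=\pm\bar v$ in $\pm x_d>0$, where $\bar v\ne0$ is tangent to $\{x_d=0\}$. Let $\bar c=p'(\bar\rho)^{1/2}$. The linearized problem has modes growing at a rate proportional to the wave number if $d=3$, or if $d=2$ and $|\bar v|<\sqrt2\,\bar c$; see \cite{Miles,FM}. If $d=2$ and $|\bar v|>\sqrt2\,\bar c$ there are no such modes, and Coulombel--Secchi \cite{CS04,CS08} proved that small smooth compatible perturbations evolve as vortex sheets. The existence theories for shocks \cite{Majda}, current-vortex sheets \cite{CW,Tr} and elastic vortex sheets \cite{CHWY} also rest on hypotheses that exclude growing modes.

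Our aim is to prove that growing modes do have to be excluded. Near a planar front that has one, a generic smooth perturbation launches no piecewise smooth solution, however short the time interval and however many derivatives one is prepared to lose.

For linear boundary problems the necessity of the Lopatinskii condition is due to Hersh \cite{Hersh} and Kajitani \cite{Kaj}. In the linear theory, solvability implies an estimate by the closed graph theorem. This step has no nonlinear counterpart. The nonlinear results on compressible interfaces instead follow Ebin \cite{Ebin}, and show that a solution map, if there is one, cannot depend on the data as a well-posed problem requires. See Guo--Tice \cite{GT} for the Rayleigh--Taylor problem, Xie--Zhao \cite{XZ} for vortex sheets with Mach number in a compact subinterval of $(0,\sqrt2)$, and \cite{XGZ,MX} for related models. Such statements leave open whether any smooth datum fails to have a solution. Nonexistence is known for two-dimensional incompressible sheets, because sufficiently regular ones are analytic \cite{Leb,Wu}. That argument is not available in a fluid which carries sound waves. For the Cauchy problem for a non-hyperbolic system, M\'etivier \cite{Met} proved that most data in $H^{s'}$ have no local $H^s$ solution when $s'<2s-1-d/2$; see also \cite{NT}. The restriction on $s'$ is inherent in the microlocal regularity theory used there, which therefore does not reach $C^\infty$ data. We know of no earlier nonexistence theorem for unstable compressible vortex sheets or shock fronts.

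There are two difficulties. First, the unstable component of a smooth datum is smaller than every power of the wave number, while the quadratic terms generated by a hypothetical $H^k$ solution are only known to decay like a fixed power. These terms might cancel the growth. To rule this out one needs an estimate for an ill-posed problem. Second, this estimate must hold at all frequencies. The front may be characteristic, so the reduced system of ODEs has poles, and the roots of the Lopatinskii determinant may be multiple and may run into the poles. For \eqref{euler} with $d=3$ this always happens: when the wave vector is orthogonal to $\bar v$, a double root lies on the poles of both sides.

We handle the second difficulty with the idea of Chen--Hu--Wang \cite{CHW17,CHW18}, devised to prove the \emph{stability} of elastic vortex sheets when roots and poles coincide. Instead of diagonalizing the system, one brings its non-characteristic part to the form
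\[
\frac{d}{dx_d}\begin{pmatrix}W^{\inc}\\ W^{\out}\end{pmatrix}
=\begin{pmatrix}\mathbb G&*\\0&\mathbb H\end{pmatrix}
\begin{pmatrix}W^{\inc}\\ W^{\out}\end{pmatrix}+\text{source terms}.
\]
The outgoing mode then satisfies a closed equation and is estimated first. The incoming mode is recovered from the boundary conditions, and the characteristic components from coercivity. We need only the constant-coefficient form of this idea, and we use it twice. Away from the roots, it bounds the trace of $W^{\out}$ uniformly up to the poles. At a root, the boundary conditions prescribe a component of that trace, and the closed equation turns this into a constraint on the initial data.

For the first difficulty we prove that a solution with a prescribed bound is controlled by its data. This is a conditional stability estimate in the sense of John \cite{John}. For each wave vector we move the line of integration of the Laplace transform off the roots, as in the classical constructions of fundamental solutions \cite{Hor}. The resulting estimate loses derivatives. The loss is harmless because, by interpolation with the prescribed bound, the quadratic terms are superlinear in the $L^2$ norm. It follows that the unstable component of a solvable datum is superlinearly small, and an explicit pulse violates this. The use of dual modes to find necessary conditions on the data is in the spirit of \cite{Met}.

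Section \ref{sec2} formulates the problem and states the results. Section \ref{sec3} reduces them to the construction of one sequence of pulses. Section \ref{sec4} separates the modes and studies the roots, and Section \ref{sec5} derives the estimates away from the roots and at the roots. The proofs are completed in Section \ref{sec6}.

\section{Preliminaries and Main Results}\label{sec2}

Let $d\ge2$ and $x=(y,x_d)$ with $y\in\Y$, where $\Y=\R^{d-1}$ or $\Y=(\R/2\pi\mathbb Z)^{d-1}$. Consider a system $\p_tU+\sum_j\mathsf A_j(U)\p_jU=0$ on the two sides of a front $x_d=\varphi(t,y)$, near a planar solution $U=\bar U^\pm$, $\varphi=0$. We straighten the front by setting
\[
V(t,y,z)=\big(U(t,y,\varphi+z)-\bar U^+,\ U(t,y,\varphi-z)-\bar U^-\big)\in\R^N,
\]
for $(y,z)\in\Omega:=\Y\times\R_+$. With $\p_d=\p_z$, the problem takes the form
\begin{equation}\label{P}
\begin{cases}
\p_tV+\displaystyle\sum_{j=1}^d\cA_j(V,\p_t\varphi,\nabla\varphi)\p_jV=0,& z>0,\\
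e_0\,\p_t\varphi+\cB(V,\nabla\varphi)=0,& z=0.
\end{cases}
\end{equation}
Here $e_0=(1,0,\dots,0)^\top\in\R^{1+q}$, the function $\cB$ has values in $\R^{1+q}$, and $\cB(0,0)=0$. We take \eqref{P}, with arbitrary smooth real $\cA_j$ and $\cB$, as our starting point. A problem with a fixed boundary is included by taking $\p_t\varphi=0$ as the first boundary condition.

We assume that the coefficients are defined for all arguments. If they are defined only for small $V$, we replace $V$ in them by a small smooth function equal to $V$ near $0$. A solution with small data does not see this change for a short time, so the results apply to the small data of the original problem.

The linearization of \eqref{P} at zero is given by
\[
LV:=\p_tV+\sum_{j=1}^dA_j\p_jV,\qquad
\fB(V,\varphi):=e_0\p_t\varphi+\sum_{j=1}^{d-1}b_j\p_j\varphi+BV|_{z=0},
\]
with constant $A_j$, $b_j$ and $B$. Our first hypothesis is
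\begin{itemize}
\item[(H1)] There is a smooth positive definite symmetric matrix $S(V)$ such that all $S\cA_j$ are symmetric.
\end{itemize}
After a linear change of $V$ we have $S(0)=I$, so the $A_j$ are symmetric. Let $E^{\inc}$ be the sum of the eigenspaces of $A_d$ with positive eigenvalues. The other two hypotheses are
\begin{itemize}
\item[(H2)] $\dim E^{\inc}=q$, \ $\ker A_d\subset\ker B$, \ and \ $BE^{\inc}+\R e_0=\R^{1+q}$.
\item[(H3)] The problem $LV=0$, $\fB(V,\varphi)=0$ has a nonzero solution $e^{\tau t+i\eta\cdot y}(W(z),\psi)$ with $\Re\tau>0$, $\eta\in\R^{d-1}$ and $W\in H^1(\R_+)$.
\end{itemize}
Hypothesis (H2) says that the one-dimensional problem is well posed, and (H3) is violent instability.

To respect constraints such as $\operatorname{div}H=0$, it is useful to perturb only some components of $V$. We call a subspace $D\subset\R^N$ \emph{admissible} if, whenever $\Re\tau>0$ and $\eta\in\R^{d-1}$, the only solution of
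\begin{equation}\label{adj}
\Big(\bar\tau-i\sum_{j<d}\eta_jA_j\Big)Y=A_dY'\qquad(z>0)
\end{equation}
that is orthogonal to $D$ for every $z$ is $Y=0$. The choice $D=\R^N$ is always admissible.

Next we describe the solutions and the data. Let $k>d/2+2$ be an integer. An \emph{$H^k$-solution on $[0,T]$ with bound $M$} is a pair $(V,\varphi)$ which is Lipschitz in $t$ with values in $L^2(\Omega)\times L^2(\Y)$, solves \eqref{P}, and satisfies
\[
\|V(t)\|_{H^k(\Omega)}+\|\varphi(t)\|_{H^k(\Y)}\le M\qquad(0\le t\le T).
\]
By interpolation and \eqref{P}, it is of class $C^1$. We denote by $\cS(M,T)$ the set of initial data of such solutions. A datum is \emph{solvable} if it belongs to $\cS(M,T)$ for some $M$ and some $T>0$.

Let $Q=\{|y|<1,\ 0<z<1\}$. For $1<\sigma<\infty$ define the Gevrey norm
\[
\|v\|_\sigma:=\sup_\alpha\frac{\|\p^\alpha v\|_{L^\infty}}{|\alpha|!^{\sigma}},
\]
and let $X^\sigma$ be the completion of $\{v\in C_c^\infty(Q;D):\|v\|_\sigma<\infty\}$ in this norm. Let $X^\infty$ be the closure of $C_c^\infty(Q;D)$ in $C^\infty(\overline\Omega)$. These are Baire spaces. Their elements vanish to infinite order at $z=0$, so the data $(v,0)$ satisfy the compatibility conditions of every order.

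\begin{Theorem}\label{main}
Assume {\rm(H1)--(H3)}, and let $D$ be admissible. There is an integer $k$, depending only on the linearized problem, for which the following statements hold.
\begin{itemize}
\item[(i)] Let $1<\sigma\le\infty$. The set of $v\in X^\sigma$ such that $(v,0)$ is solvable is meager in $X^\sigma$. In particular, there are arbitrarily small $v\in X^\sigma$ for which \eqref{P} has no $H^k$-solution on any time interval.
\item[(ii)] Let $\Y=\R^{d-1}$. Let $\mathcal C$ be a closed subset of $H^\infty(\Omega)\times H^\infty(\Y)$ which is invariant under the addition of $(v,0)$, $v\in C_c^\infty(\Omega;D)$. Then the solvable data form a meager subset of $\mathcal C$.
\item[(iii)] The only $H^k$-solution with zero initial data is zero.
\end{itemize}
\end{Theorem}

In (ii) one may take for $\mathcal C$ the set of all data, with flat or curved fronts, that satisfy the compatibility conditions of every order.

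\begin{Theorem}\label{appl}
The hypotheses of Theorem \ref{main} hold at the following planar fronts.
\begin{itemize}
\item[(a)] Vortex sheets of \eqref{euler}, if $d=3$ and $\bar v\neq0$, or if $d=2$ and $0<|\bar v|<\sqrt2\,\bar c$. Here one can take $k=7$.
\item[(b)] All vortex sheets with nonzero velocity jump of the non-isentropic Euler equations in three dimensions.
\item[(c)] Current-vortex sheets in ideal compressible MHD, and vortex sheets in the elastic fluids of \cite{CHW18}, whenever they have a growing mode.
\item[(d)] Lax shocks of a symmetrizable system of conservation laws which satisfy Majda's one-dimensional stability condition and have a growing mode.
\end{itemize}
In {\rm(a)--(c)} one can take for $D$ the space of velocity perturbations.
\end{Theorem}

\begin{Remark}
Part (a) shows that the threshold $\sqrt2$ of \cite{CS08} is sharp for the existence of solutions. The endpoint is discussed in Remark \ref{endpoint}. For the two-dimensional elastic sheets of \cite{CHW18}, growing modes exist when $\bar F_{11}^2+\bar F_{12}^2<\bar v^2<2\bar c^2+\bar F_{11}^2+\bar F_{12}^2$; see \cite[Lemma 5.1]{CHW17}. Shocks with growing modes occur in gas dynamics for suitable equations of state \cite[Chapter 15]{BS}. For piecewise analytic data, in contrast with (i), local solutions were constructed by Harabetian \cite{Har}.
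\end{Remark}

\begin{Remark}
The theorems concern solutions with a single front, defined along the whole of $\Y$. They do not exclude weak solutions with a more complicated structure. The unstable background is planar: in (ii) the obstruction is placed far out along the front, where the data are nearly constant. We make no claim about closed fronts.
\end{Remark}

\section{Reduction of the System}\label{sec3}

In this section we rewrite \eqref{P} as a constant-coefficient problem with a superlinear source. We then deduce parts (i) and (ii) of Theorem \ref{main} from a statement about pulses.

Let $m\ge1$ be the integer given by Lemma \ref{lower} below, and fix an integer
\begin{equation}\label{k}
k>m+\frac{d+3}{2}.
\end{equation}
We write $\tn{f}_m$ for the norm of $L^2(\R_+;H^m(\Y))$, and
\[
\cE_s(t):=\|V(t)\|_{H^s(\Omega)}+\|\varphi(t)\|_{H^s(\Y)},\qquad \cE:=\cE_0 .
\]

\begin{Lemma}\label{remainder}
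There is $\theta\in(0,1)$ such that every $H^k$-solution with bound $M$ satisfies $LV=f$ and $\fB(V,\varphi)=g$, where
\begin{equation}\label{super}
\tn{f(t)}_m+\|g(t)\|_{H^m(\Y)}\le C_M\,\cE(t)^{1+\theta}.
\end{equation}
Moreover $\|\p_tV\|_{L^2}+\|\p_t\varphi\|_{L^2}\le C_M$.
\end{Lemma}

\begin{proof}
We have $f=-\sum_j(\cA_j-A_j)\p_jV$, and $g$ is a smooth function of $(V|_{z=0},\nabla\varphi)$ vanishing to second order at $0$. By \eqref{k} there is a real $n$ with $(d+1)/2<n<k-m-1$. The Sobolev and trace inequalities give
\begin{align*}
\|V\|_{L^\infty}+\|\nabla\varphi\|_{L^\infty}+\|\nabla V\|_{L^2(\R_+;L^\infty(\Y))}&\le C\cE_n,\\
\sup_z\|V(\cdot,z)\|_{H^m(\Y)}+\|\nabla\varphi\|_{H^m(\Y)}+\tn{\nabla V}_m&\le C\cE_{m+1}.
\end{align*}
By the first boundary condition, $\p_t\varphi$ obeys the same bounds as $\nabla\varphi$, with constants depending on $M$. We apply Moser's product and composition inequalities on $\Y$ for each $z$, and then interpolate between $L^2$ and $H^k$:
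\[
\tn{f}_m+\|g\|_{H^m}\le C_M\,\cE_n\,\cE_{m+1}\le C_M\,\cE^{\,2-(n+m+1)/k}.
\]
This is \eqref{super} with $\theta=1-(n+m+1)/k$. The last assertion follows directly from \eqref{P}.
\end{proof}

\begin{Lemma}\label{closed}
If a sequence in $\cS(M,T)$ converges in the sense of distributions, then its limit belongs to $\cS(M,T)$.
\end{Lemma}

\begin{proof}
The corresponding solutions are bounded in $H^k$ and uniformly Lipschitz in $t$ with values in $L^2$. Hence a subsequence converges in $C([0,T];H^{k-1}_{\rm loc})$, up to the boundary. Since $k-1>d/2+1$, the first spatial derivatives converge locally uniformly, and by \eqref{P} so do the time derivatives. The limit solves \eqref{P}, and the bounds persist by weak lower semicontinuity.
\end{proof}

The next lemma removes the part of a solution that starts far from the front.

\begin{Lemma}\label{cut}
Given $M,T,r_0>0$ there is $T'\in(0,T]$ with the following property. If $(v,0)\in\cS(M,T)$ and $v=0$ for $r_0<z<3r_0$, then $(v\mathbf 1_{\{z<2r_0\}},0)\in\cS(M,T')$.
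\end{Lemma}

\begin{proof}
Let $c_M>0$ bound the moduli of the eigenvalues of $\cA_d$ along all solutions with bound $M$, and put $T'=\min\{T,r_0/(2c_M)\}$. Take the scalar product of the interior equation with $S(V)V$ and integrate over $\Y\times(r_0+c_Mt,\,3r_0-c_Mt)$. The coefficients are Lipschitz and the lateral terms have a favorable sign. By Gronwall's lemma $V$ vanishes in this region, hence for $3r_0/2<z<5r_0/2$ and $t\le T'$. Zero solves the interior equation for any $\varphi$. Therefore $(V\mathbf 1_{\{z<2r_0\}},\varphi)$ is an $H^k$-solution on $[0,T']$ with bound $M$.
\end{proof}

The heart of the matter is the following statement.

\begin{Proposition}\label{pulse}
Let $M,T,r_0>0$ and $1<\sigma<\infty$. There are $v_n\in C_c^\infty(Q\cap\{z<r_0\};D)$ such that $\|v_n\|_\sigma\to0$ and $(v_n,0)\notin\cS(M,T)$ for all $n$.
\end{Proposition}

We show now that it implies (i) and (ii). The solvable data form the union of the sets $\cS(M,1/M)$, $M\in\mathbb N$. By Lemma \ref{closed} these sets are closed in the topologies under consideration, so it suffices to prove that they have empty interior. Note that $\|v_n\|_\sigma\to0$ implies $v_n\to0$ in $C^\infty$ and in $H^\infty$.

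For (i), suppose that $(v,0)\in\cS(M,1/M)$ for all $v$ in a nonempty open subset of $X^\sigma$. By density this subset contains some $v$ supported in $\{z>3r_0\}$, with $r_0>0$. Let $T'$ be given by Lemma \ref{cut} for $T=1/M$. Let $v_n$ be given by Proposition \ref{pulse} for $M$, $T'$ and $r_0$, with any finite index if $\sigma=\infty$. For large $n$ we have $(v+v_n,0)\in\cS(M,1/M)$. Lemma \ref{cut} then gives $(v_n,0)\in\cS(M,T')$, a contradiction.

For (ii), suppose that $\cS(M,1/M)$ contains a neighborhood in $\mathcal C$ of some $(v,\varphi_0)\in\mathcal C$. Let $v_n$ be given by Proposition \ref{pulse} with $T=1/M$. Sobolev norms are translation invariant. So for one large $n$, the datum $(v+v_n(\cdot-y_0),\varphi_0)$ lies in this neighborhood for all $y_0\in\R^{d-1}$. Translating, we get
\[
\big(v(\cdot+y_0)+v_n,\ \varphi_0(\cdot+y_0)\big)\in\cS(M,1/M).
\]
As $|y_0|\to\infty$, Lemma \ref{closed} gives $(v_n,0)\in\cS(M,1/M)$, again a contradiction.

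It remains to prove Proposition \ref{pulse} and part (iii).

\section{Analysis in the Frequency Space}\label{sec4}

Throughout this section $\zeta=(\tau,\eta)\in\C\times\R^{d-1}$ and $\gamma=\Re\tau>0$. Set
\[
K=\tau I+i\sum_{j<d}\eta_jA_j,\qquad b(\zeta)=\tau e_0+i\sum_{j<d}\eta_jb_j .
\]
The Fourier--Laplace transform of the linearized problem is
\begin{equation}\label{ode}
KW+A_dW'=F\quad(z>0),\qquad BW(0)+b(\zeta)\psi=G,
\end{equation}
with $W\in H^1(\R_+;\C^N)$ and $\psi\in\C$. Here $\|\cdot\|$ denotes the norm of $L^2(\R_+)$, and the constants $C,c_0>0$ do not depend on $\zeta$.

\subsection{Poles and the outgoing mode}

After an orthogonal change of variables, $A_d=\operatorname{diag}(0,\Lambda)$ with $\Lambda$ invertible. We split $W=(W^c,W^{\nc})$ and $K=(K_{ij})_{i,j=0,1}$ accordingly. By (H2), $B=(0,B_1)$. The block $K_{00}-\tau I$ is skew-Hermitian, so $K_{00}$ is invertible. Eliminating $W^c$ gives
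\begin{equation}\label{red}
(W^{\nc})'=\bA W^{\nc}+PF,
\end{equation}
where
\[
\bA=-\Lambda^{-1}\big(K_{11}-K_{10}K_{00}^{-1}K_{01}\big),\qquad
P=\Lambda^{-1}\big(-K_{10}K_{00}^{-1},\ I\big).
\]
These matrices are rational in $\zeta$ and homogeneous of degrees $1$ and $0$. They may have poles on $\{\gamma=0\}$.

An eigenvalue $i\mu$ of $\bA$ with $\mu\in\R$ would give a null vector of $K+i\mu A_d$, which is impossible since $\gamma>0$. Let $E_-(\zeta)$ be the stable subspace of $\bA$. It is the range of a spectral projector which is continuous in $\zeta$ and holomorphic in $\tau$. At $\eta=0$ we have $\bA=-\tau\Lambda^{-1}$ and $E_-=E^{\inc}$. Hence $\dim E_-=q$ everywhere.

Choose a unitary matrix $(Q_{\inc},Q_{\out})$ whose first $q$ columns span $E_-(\zeta)$. In this basis $\bA$ is block upper triangular. Thus the outgoing mode $W^{\out}=Q_{\out}^*W^{\nc}$ satisfies the closed equation
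\begin{equation}\label{outeq}
(W^{\out})'=\mathbb HW^{\out}+Q_{\out}^*PF,
\end{equation}
where $Q_{\out}^*\bA=\mathbb HQ_{\out}^*$ and the eigenvalues of $\mathbb H$ have positive real parts. Although $\mathbb H$ and $P$ may blow up at the poles, the trace of $W^{\out}$ is controlled uniformly.

\begin{Lemma}\label{outgoing}
For $\xi\in E_-(\zeta)^\perp$ let $Y(z)=P^*e^{-z\bA^*}\xi$. Then $Y$ solves \eqref{adj}, $Y^{\nc}(0)=\Lambda^{-1}\xi$, and $\gamma\|Y\|^2\le C|\xi|^2$. If $W\in H^1(\R_+)$ and $F=KW+A_dW'$, then
\begin{equation}\label{trace}
\xi^*W^{\nc}(0)=-\int_0^\infty Y^*F\,dz .
\end{equation}
In particular $|W^{\out}(0)|\le C\gamma^{-1/2}\|F\|$.
\end{Lemma}

\begin{proof}
Write $\xi=Q_{\out}\xi'$. Then $Y^*=\xi'^*e^{-z\mathbb H}Q_{\out}^*P$, which decays exponentially. Since $W^{\out}$ is bounded, \eqref{outeq} gives
\[
W^{\out}(0)=-\int_0^\infty e^{-z\mathbb H}Q_{\out}^*PF\,dz,
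\]
and \eqref{trace} follows. Applying \eqref{trace} to all $W\in C_c^\infty(0,\infty)$ and integrating by parts, we find $K^*Y=A_dY'$, which is \eqref{adj}. The value of $Y^{\nc}(0)$ is read off from $P$. Finally,
\[
0=\Re\int_0^\infty Y^*(K^*Y-A_dY')\,dz=\gamma\|Y\|^2+\tfrac12\,\xi^*\Lambda^{-1}\xi .
\]
This proves the bound for $Y$. The bound for $W^{\out}(0)$ follows from \eqref{trace}.
\end{proof}

Let $s(\zeta)$ be the least singular value of the Lopatinskii map
\[
\mathcal L(\zeta):E_-(\zeta)\times\C\to\C^{1+q},\qquad (w,\psi')\mapsto B_1w+\psi'\,b(\zeta)/|\zeta| .
\]
The function $s$ is continuous, bounded and homogeneous of degree $0$. It vanishes exactly when \eqref{ode} has a nonzero solution with $F=0$ and $G=0$.

\begin{Lemma}\label{resolvent}
If $\gamma\ge1$ and $s(\zeta)>0$, every solution of \eqref{ode} satisfies
\[
\|W\|+|\psi|\le Cs(\zeta)^{-1}\big(\|F\|+|G|\big).
\]
\end{Lemma}

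\begin{proof}
Let $w$ be the orthogonal projection of $W^{\nc}(0)$ on $E_-$. The boundary condition reads
\[
\mathcal L(\zeta)(w,|\zeta|\psi)=G-B_1Q_{\out}W^{\out}(0).
\]
By Lemma \ref{outgoing}, $|W^{\nc}(0)|+|\psi|\le Cs^{-1}(\|F\|+|G|)$. All components of $W$, including the characteristic ones, are then bounded by the identity
\[
\gamma\|W\|^2=\Re\int_0^\infty W^*F\,dz+\tfrac12W^{\nc}(0)^*\Lambda W^{\nc}(0).\qedhere
\]
\end{proof}

\subsection{Roots of the Lopatinskii determinant}

Define
\[
Z_\eta:=\{\tau:\Re\tau>0,\ s(\tau,\eta)=0\},\qquad
\delta(\zeta):=\min\{\Re\tau,\ \operatorname{dist}(\tau,Z_\eta)\}.
\]
We use four standard facts about semialgebraic sets; see \cite{BCR,vdD}.
\begin{itemize}
\item[(S1)] A set defined from semialgebraic sets by a first-order formula is semialgebraic.
\item[(S2)] In a semialgebraic family of discrete sets, the cardinalities are finite and uniformly bounded.
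\item[(S3)] A positive semialgebraic function of $\varepsilon\in(0,1]$ is at least $c_0\varepsilon^m$ near $0$, for some $m$.
\item[(S4)] A semialgebraic surjection onto an open subset of a sphere has a semialgebraic section, and this section is $C^1$ on a dense open subset.
\end{itemize}
A vector $w$ belongs to $E_-(\zeta)$ if and only if $\prod_{j=1}^q(\bA-\mu_j)w=0$ for some $\mu_j$ with $\Re\mu_j<0$. So by (S1) the family $E_-(\zeta)$, the function $s$, the family $Z_\eta$ and the function $\delta$ are semialgebraic.

\begin{Lemma}\label{lower}
There are $R>0$ and integers $N_0,m\ge1$ such that each $Z_\eta$ has at most $N_0$ elements, and
\begin{equation}\label{slow}
s(\zeta)\ge c_0\quad\text{if }|\tau|\ge R|\eta|,\qquad\quad
s(\zeta)\ge c_0\Big(\frac{\delta(\zeta)}{|\zeta|}\Big)^m\quad\text{for all }\zeta .
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1.} Let $|\tau|\ge R|\eta|$ with $R$ large. Then $\bA/\tau=-\Lambda^{-1}+O(1/R)$, uniformly in $\gamma>0$. Consider the spectral projector of $\bA/\tau$ for the $q$ eigenvalues near the negative eigenvalues of $-\Lambda^{-1}$. It is $O(1/R)$-close to the orthogonal projector on $E^{\inc}$. Along the path $(\tau,\mu\eta)$, $0\le\mu\le1$, the corresponding eigenvalues of $\bA$ are never purely imaginary, and at $\mu=0$ they have negative real parts. Hence the range of this projector is $E_-(\zeta)$. Moreover $b(\zeta)/|\zeta|=(\tau/|\tau|)e_0+O(1/R)$. The first bound in \eqref{slow} now follows from (H2).

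\emph{Step 2.} Near any $\zeta_0$, choose a basis of $E_-(\zeta)$ that is continuous in $\zeta$ and holomorphic in $\tau$. The determinant formed by $b(\zeta)$ and the images of this basis under $B_1$ has the same two properties and vanishes exactly where $s$ does. By Step 1 and the identity theorem on the half-plane, each $Z_\eta$ is discrete. So (S2) gives $N_0$. By Hurwitz's theorem,
\begin{equation}\label{hurwitz}
\tau_0\in Z_{\eta_0},\quad \eta_n\to\eta_0\quad\Longrightarrow\quad\operatorname{dist}(\tau_0,Z_{\eta_n})\to0 .
\end{equation}

\emph{Step 3.} For $0<\varepsilon\le1$ let $\nu(\varepsilon)=\inf\{s(\zeta):|\zeta|=1,\ \delta(\zeta)\ge\varepsilon\}$. If $\nu(\varepsilon)=0$, a minimizing sequence $\zeta_n$ has a subsequence converging to some $\zeta_0$ with $\Re\tau_0\ge\varepsilon$ and $s(\zeta_0)=0$. Then \eqref{hurwitz} gives $\delta(\zeta_n)\to0$ along it, a contradiction. Thus $\nu$ is positive, nondecreasing and semialgebraic. By (S3) and homogeneity we obtain the second bound in \eqref{slow}.
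\end{proof}

We next select a smooth branch of roots, on which the boundary conditions constrain the outgoing mode.

\begin{Lemma}\label{branch}
There are a nonempty open cone $\Gamma\subset\R^{d-1}\setminus\{0\}$, a number $\beta\in(0,1]$, and functions $\tau(\eta)\in\C$ and $\ell(\eta)\in\C^{1+q}$ with the following properties. They are homogeneous of degrees $1$ and $0$, and of class $C^1$ near $\overline\Gamma\setminus\{0\}$. For $\eta\in\Gamma$ and $\zeta=(\tau(\eta),\eta)$,
\[
\Re\tau(\eta)\ge\beta|\eta|,\qquad|\ell|=1,\qquad\ell^*b(\zeta)=0,\qquad
\xi:=B_1^*\ell\in E_-(\zeta)^\perp\setminus\{0\}.
\]
\end{Lemma}

\begin{proof}
By (H3) some $Z_\eta$ is nonempty, and $\eta\ne0$ by \eqref{slow}. By \eqref{hurwitz} and homogeneity, $Z_\eta\ne\emptyset$ on a nonempty open subset of the unit sphere. At a root the map $\mathcal L$ is not onto, so there is a unit vector $\ell$ orthogonal to its range. The set of such triples $(\eta,\tau,\ell)$ is semialgebraic. We apply (S4), shrink the open set, and extend by homogeneity.

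It remains to check that $\xi\ne0$. By (H2), the orthogonal complement of $BE^{\inc}$ is spanned by a real vector $\ell_0$ with $\ell_0\cdot e_0\ne0$. If $\xi=0$, then $\ell$ is a multiple of $\ell_0$. But the $b_j$ are real, so $\Re(\ell_0\cdot b(\zeta))=\gamma\,\ell_0\cdot e_0\ne0$. This contradicts $\ell^*b(\zeta)=0$.
\end{proof}

For $\eta\in\Gamma$, let $Y_\eta$ be the function of Lemma \ref{outgoing} associated with these $\zeta$ and $\xi$. By homogeneity $Y_{\lambda\eta}(z)=Y_\eta(\lambda z)$ for $\lambda>0$, and $\|Y_\eta\|\le C$ for $|\eta|\ge1$. Multiplying the boundary condition in \eqref{ode} by $\ell^*$ and using \eqref{trace}, we see that every solution of \eqref{ode} at $\tau=\tau(\eta)$ satisfies
\begin{equation}\label{constraint}
\ell(\eta)^*G+\int_0^\infty Y_\eta^*F\,dz=0 .
\end{equation}

\section{Estimates in Each Case}\label{sec5}

A hat denotes the Fourier transform in $y$. When $\Y$ is the torus, $\eta$ runs over $\mathbb Z^{d-1}$ and integrals in $\eta$ are sums.

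\subsection{Case 1 -- frequencies away from the roots}

We begin with a linear estimate. It holds in spite of (H3) because the functions vanish at both ends of the time interval.

\begin{Lemma}\label{linear}
Let $W\in H^1((0,1)\times\Omega)$ and $\psi\in H^1((0,1)\times\Y)$ vanish at $t=0$ and at $t=1$. Then for all $\gamma\ge1$,
\[
\int_0^1e^{-2\gamma t}\big(\|W\|_{L^2}^2+\|\psi\|_{L^2}^2\big)dt
\le C\int_0^1e^{-2\gamma t}\big(\tn{LW}_m^2+\|\fB(W,\psi)\|_{H^m}^2\big)dt,
\]
with $C$ independent of $\gamma$.
\end{Lemma}

\begin{proof}
Put $F=LW$ and $G=\fB(W,\psi)$, and extend all functions by zero in $t$. For almost every $\eta$, the Laplace transforms in $t$ of $\hat W,\hat\psi,\hat F,\hat G$ are entire and satisfy \eqref{ode}. Fix such an $\eta$. Since $Z_\eta$ has at most $N_0$ elements, there is $\gamma'\in[\gamma,\gamma+1]$ such that $\delta(\tau,\eta)\ge1/(2N_0+2)$ on the line $\Re\tau=\gamma'$.

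On this line $s^{-1}\le C(1+|\eta|)^m$. Indeed, we use the first bound in \eqref{slow} if $|\tau|\ge R|\eta|$, and the second one otherwise. Lemma \ref{resolvent} and Plancherel's theorem give
\[
\int_0^1e^{-2\gamma't}\big(\|\hat W\|^2+|\hat\psi|^2\big)dt
\le C(1+|\eta|)^{2m}\int_0^1e^{-2\gamma't}\big(\|\hat F\|^2+|\hat G|^2\big)dt .
\]
On $[0,1]$ we have $e^{-1}e^{-\gamma t}\le e^{-\gamma't}\le e^{-\gamma t}$. So $\gamma'$ may be replaced by $\gamma$ on both sides, at the cost of a factor $e^2$. It remains to integrate in $\eta$.
\end{proof}

This gives conditional stability for the nonlinear problem.

\begin{Proposition}\label{conditional}
For each $M$ there is $T_0\in(0,1]$ with the following property. Let $0<T\le T_0$, and let $(V,\varphi)$ be an $H^k$-solution on $[0,T]$ with bound $M$ and datum $(v,0)$, where $v|_{z=0}=0$ and $\|v\|_{L^2}\le T_0$. Then for all $\gamma\ge1$,
\begin{equation}\label{cond}
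I_\gamma:=\big\|e^{-\gamma t}\cE\big\|_{L^2(0,T)}\le C_{M,T}\big(\|v\|_{H^{m+1}}+e^{-\gamma T/2}\big).
\end{equation}
\end{Proposition}

\begin{proof}
Let $\kappa(t)\in[0,1]$ be smooth, equal to $1$ for $t\le T/2$ and to $0$ for $t\ge T$. The functions $W=\kappa(V-v)$ and $\psi=\kappa\varphi$ satisfy the hypotheses of Lemma \ref{linear}. With $f$ and $g$ as in Lemma \ref{remainder},
\[
LW=\kappa f-\kappa\sum_jA_j\p_jv+\kappa'(V-v),\qquad
\fB(W,\psi)=\kappa g+\kappa'\varphi\,e_0 .
\]
The terms containing $\kappa'$ are supported in $[T/2,T]$ and are bounded in $H^m$ by $C_{M,T}$. The part of $I_\gamma$ coming from $[T/2,T]$ is at most $Me^{-\gamma T/2}$. Hence Lemma \ref{linear} and \eqref{super} yield
\[
I_\gamma\le C_M\Big(\sup_{[0,T]}\cE\Big)^\theta I_\gamma+C\|v\|_{H^{m+1}}+C_{M,T}\,e^{-\gamma T/2},
\]
where $C_M$ is independent of $T$ and $\gamma$. By Lemma \ref{remainder}, $\cE(t)\le\|v\|_{L^2}+C_Mt\le(1+C_M)T_0$. So the first term on the right can be absorbed if $T_0$ is small enough in terms of $M$.
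\end{proof}

\subsection{Case 2 -- frequencies on the branch of roots}

The unstable component of a datum $v$ is the linear functional
\[
\Phi[v](\eta):=\int_0^\infty Y_\eta(z)^*\,\hat v(\eta,z)\,dz,\qquad\eta\in\Gamma .
\]
For a solvable datum it must be superlinearly small.

\begin{Proposition}\label{necessary}
Under the hypotheses of Proposition \ref{conditional}, for all $\lambda\ge2/\beta$,
\begin{equation}\label{nec}
\|\Phi[v]\|_{L^2(\Gamma\cap\{|\eta|\ge\lambda\})}\le C_{M,T}\Big(\|v\|_{H^{m+1}}^{1+\theta}+e^{-\beta\lambda T/2}\Big).
\end{equation}
\end{Proposition}

\begin{proof}
Let $\kappa$ be as above. For almost every $\eta$, the Laplace transform of $(\kappa\hat V,\kappa\hat\varphi)$ over $t>0$ solves \eqref{ode} with
\[
F=\hat v+\int_0^Te^{-\tau t}\big(\kappa\hat f+\kappa'\hat V\big)dt,\qquad
G=\int_0^Te^{-\tau t}\big(\kappa\hat g+\kappa'\hat\varphi\,e_0\big)dt .
\]
Take $\eta\in\Gamma$ with $|\eta|\ge\lambda$, and $\tau=\tau(\eta)$. Then $\Re\tau\ge\beta\lambda$, and \eqref{constraint} gives
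\[
|\Phi[v](\eta)|\le C\int_0^Te^{-\beta\lambda t}\Big(\|\hat f\|+|\hat g|+|\kappa'|\big(\|\hat V\|+|\hat\varphi|\big)\Big)dt .
\]
By Minkowski's inequality and \eqref{super}, the left side of \eqref{nec} is at most
\[
C_M\int_0^Te^{-\beta\lambda t}\cE(t)^{1+\theta}\,dt+C_{M,T}\,e^{-\beta\lambda T/2}.
\]
Put $\gamma=\beta\lambda/(1+\theta)\ge1$. Since $1+\theta<2$ and $T\le1$, H\"older's inequality bounds the last integral by $I_\gamma^{1+\theta}$. Now \eqref{cond} gives \eqref{nec}.
\end{proof}

\section{Proof of the Main Theorems}\label{sec6}

\subsection{Proof of Theorem \ref{main}}

If $v=0$, letting $\gamma\to\infty$ in \eqref{cond} shows that $\cE=0$ on $[0,T/2]$. Since $T_0$ depends only on $M$, we can repeat the argument, and (iii) follows.

We turn to Proposition \ref{pulse}. The set $\cS(M,T)$ grows as $T$ decreases, so we may assume $T\le T_0$. Fix $\eta_0\in\Gamma\cap\mathbb Z^{d-1}$ and put $\eta_*=\lambda\eta_0$, where $\lambda$ is a large integer. The ball $\mathcal N=\{|\eta-\eta_*|\le1\}$ then lies in $\Gamma\cap\{|\eta|\ge\lambda/2\}$.

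Let $0<r<\frac12\min\{r_0,1\}$, to be chosen below. Take cutoff functions $h(y)$ and $\chi(z)$ with values in $[0,1]$, in a Gevrey class of index $\sigma'\in(1,\sigma)$, such that
\[
h\not\equiv0,\quad\operatorname{supp}h\subset\{|y|<1\},\quad
\operatorname{supp}\chi\subset(r,2r),\quad\chi=1\text{ on }[5r/4,7r/4].
\]
Let $\Pi$ be the orthogonal projector on $D$, extended to $\C^N$, and define
\[
w_\lambda(y,z):=h(y)\chi(z)\,e^{i\eta_*\cdot y}\,\Pi Y_{\eta_*}(z).
\]
We claim that there is $C_1>0$, \emph{independent of $r$}, such that for all $\lambda\ge\lambda(r)$,
\begin{equation}\label{claim}
\|w_\lambda\|_\sigma\le e^{C_1r\lambda},\qquad
\|\Phi[w_\lambda]\|_{L^2(\mathcal N)}\ge e^{-C_1r\lambda}.
\end{equation}
In the proof of the claim, $C$ and $c_0$ are independent of $r$ and $\lambda$.

\emph{The upper bound.} The formula $Y_\eta=P^*e^{-z\bA^*}\xi$ and homogeneity give, for $z\le2r$, $\eta\in\mathcal N$ and all $j\ge0$,
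\begin{equation}\label{Ybound}
|Y_\eta(z)|+|\nabla_\eta Y_\eta(z)|\le Ce^{Cr\lambda},\qquad
|\p_z^jY_{\eta_*}(z)|\le C(C\lambda)^je^{Cr\lambda}.
\end{equation}
Let $M_i$ be the supremum of the derivatives of order $i$ of $h\chi$. By the Leibniz rule and $(i+j)!\ge i!\,j!$,
\[
\|w_\lambda\|_\sigma\le Ce^{Cr\lambda}\,\sup_i\frac{2^iM_i}{i!^{\sigma}}\ \sup_j\frac{(2C\lambda)^j}{j!^{\sigma}} .
\]
The first supremum is finite because $\sigma'<\sigma$, and it does not depend on $\lambda$. The second is at most $\exp(\sigma(2C\lambda)^{1/\sigma})=e^{o(\lambda)}$. This proves the first bound in \eqref{claim}.

\emph{The lower bound.} At the frequency $(\tau(\eta_0),\eta_0)$, consider on $E_-^\perp$ the Hermitian form
\[
\xi\longmapsto\int_0^1\big|\Pi P^*e^{-z\bA^*}\xi\big|^2dz .
\]
It is positive definite. Indeed, if it vanishes at $\xi$, the corresponding $Y$ satisfies $\Pi Y\equiv0$ by analyticity. Since $D$ is admissible, $Y=0$, and hence $\xi=0$ by Lemma \ref{outgoing}. The space $E_-^\perp$ is invariant under $\bA^*$, and $|e^{-z_0\bA^*}\xi|\ge e^{-Cz_0}|\xi|$. Therefore
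\[
\int_{z_0}^{z_0+1}|\Pi Y_{\eta_0}|^2dz\ge c_0e^{-Cz_0}\qquad(z_0\ge0).
\]
Now
\[
\Phi[w_\lambda](\eta)=\hat h(\eta-\eta_*)\int_0^\infty\chi\,Y_\eta^*\,\Pi Y_{\eta_*}\,dz,
\]
with $\hat h(0)>0$ and $Y_{\eta_*}(z)=Y_{\eta_0}(\lambda z)$. Taking $z_0=5r\lambda/4$, we find for $r\lambda\ge2$ that
\[
\Phi[w_\lambda](\eta_*)\ge c_0\lambda^{-1}e^{-Cr\lambda}.
\]
On the torus this proves the second bound in \eqref{claim}. On $\R^{d-1}$, \eqref{Ybound} shows that $\Phi[w_\lambda]$ has Lipschitz constant at most $Ce^{Cr\lambda}$ on $\mathcal N$. So its modulus is at least half of its value at $\eta_*$ on a ball of radius $c_0\lambda^{-1}e^{-Cr\lambda}$, with new constants. The claim follows in this case too.

\emph{Conclusion.} Put $a=4C_1r/\theta$, and fix $r$ so small that
\[
a+C_1r<\beta T/4 .
\]
Let $v_\lambda=e^{-a\lambda}w_\lambda$. Its real and imaginary parts belong to $C_c^\infty(Q\cap\{z<r_0\};D)$. By \eqref{claim}, their Gevrey norms are at most $e^{-(a-C_1r)\lambda}$, which tends to $0$. Their $H^{m+1}$ norms are at most a constant times this quantity. Suppose that both of them, paired with $\varphi(0)=0$, belong to $\cS(M,T)$. We apply \eqref{nec} to each, with $\lambda/2$ in place of $\lambda$. By the linearity of $\Phi$ and \eqref{claim},
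\[
e^{-(a+C_1r)\lambda}\le C_{M,T}\Big(e^{-(1+\theta)(a-C_1r)\lambda}+e^{-\beta T\lambda/4}\Big).
\]
But $(1+\theta)(a-C_1r)\ge a+2C_1r$, so this is false for large $\lambda$. Thus for every large $\lambda$, the real or the imaginary part of $v_\lambda$ gives a datum outside $\cS(M,T)$. This proves Proposition \ref{pulse}. By Section \ref{sec3}, Theorem \ref{main} follows, with any $k$ satisfying \eqref{k}. \qed

\subsection{Proof of Theorem \ref{appl}}

\emph{The Euler equations.} We use the unknowns $(p,u)$, together with the entropy in case (b). Then (H1) holds with a diagonal symmetrizer. After a Galilean transformation the background velocities are $\pm\bar v$. Let $\rho_\pm$ and $c_\pm$ be the background densities and sound speeds, and let $\mathbf n=(-\nabla\varphi,1)$.

The Rankine--Hugoniot conditions say that $J=\rho(u\cdot\mathbf n-\p_t\varphi)$ is continuous and that $J[u]+[p]\mathbf n=0$. Near the planar sheet $[u]$ is not parallel to $\mathbf n$, so they reduce to
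\begin{equation}\label{bc}
\p_t\varphi=u^+\cdot\mathbf n,\qquad(u^+-u^-)\cdot\mathbf n=0,\qquad p^+=p^- .
\end{equation}
This has the form \eqref{P} with $q=2$. In terms of the perturbations, $\ker A_d=\{p^\pm=u_d^\pm=0\}\subset\ker B$, and $p^\pm=\pm\rho_\pm c_\pm u_d^\pm$ on $E^{\inc}$. A vector of $E^{\inc}$ with $u_d^+=u_d^-$ and $p^+=p^-$ is therefore zero, which gives (H2).

Suppose that a solution of \eqref{adj} has zero velocity components. The remaining rows then say that its other components are annihilated by $\bar\tau\mp i\bar v\cdot\eta\ne0$. So the space of velocities is admissible.

Put $w=\bar v\cdot\eta$, $\tau_\pm=\tau\pm iw$, and $\omega_\pm=(\tau_\pm^2/c_\pm^2+|\eta|^2)^{1/2}$ with $\Re\omega_\pm>0$. The decaying solutions on the two sides have traces $(p^\pm,u_d^\pm)$ proportional to $(\rho_\pm\tau_\pm,\pm\omega_\pm)$. For $|\zeta|=1$ the lengths of these vectors are bounded above and below. The linearized boundary conditions are equivalent to $\tau_\pm\psi=u_d^\pm$ and $p^+=p^-$. Up to sign, their determinant is
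\[
\Delta=\rho_+\tau_+^2\omega_-+\rho_-\tau_-^2\omega_+ .
\]
Thus $s$ and $\Delta$ have the same zeros, and $s\ge c_0|\Delta|$ for $|\zeta|=1$.

For (b), take unit vectors $\eta$ with $w=\varepsilon\downarrow0$, which is possible since $d=3$. Put $\tau=\varepsilon X$. Then
\[
\varepsilon^{-2}\Delta\to\rho_+(X+i)^2+\rho_-(X-i)^2
\]
locally uniformly in $\Re X>0$. The limit has a zero with real part $2\sqrt{\rho_+\rho_-}/(\rho_++\rho_-)>0$. So (H3) follows from Hurwitz's theorem.

For (a), we have $\rho_\pm=\bar\rho$ and $c_\pm=\bar c$. Using $\tau_\pm^2=\bar c^2(\omega_\pm^2-|\eta|^2)$ we obtain the factorizations (compare \cite{CS04})
\begin{gather*}
\Delta=\bar\rho\,\bar c^2(\omega_++\omega_-)(\omega_+\omega_--|\eta|^2),\\
\bar c^4(\omega_+^2\omega_-^2-|\eta|^4)=(\tau^2+a_1)(\tau^2-a_0),
\end{gather*}
where
\[
a_{1}=\bar c|\eta|\sqrt{4w^2+\bar c^2|\eta|^2}+w^2+\bar c^2|\eta|^2,\qquad
a_{0}=\bar c|\eta|\sqrt{4w^2+\bar c^2|\eta|^2}-w^2-\bar c^2|\eta|^2 .
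\]
Since $a_0a_1=w^2(2\bar c^2|\eta|^2-w^2)$, we have $a_0>0$ exactly when $0<|w|<\sqrt2\,\bar c|\eta|$. In that case, at $\tau=\sqrt{a_0}$ we have $\omega_-=\overline{\omega_+}$. So $\omega_+\omega_-$ is positive, hence equal to $|\eta|^2$, and $\sqrt{a_0}\in Z_\eta$. Such $\eta$ exist under the assumptions of (a), and this proves (H3).

It remains to compute $m$. Let $|\zeta|=1$. Each root of $\tau^2-a_0$ lies in $Z_\eta$ or in $\{\Re\tau\le0\}$, so $|\tau^2-a_0|\ge\delta^2$. Next, $\Re\omega_\pm\ge\gamma/\bar c$ and $a_1\ge2\bar c^2|\eta|^2$. Hence both $|\omega_++\omega_-|$ and $|\tau^2+a_1|$ are at least $c_0\gamma$.

These two factors extend continuously to the closed hemisphere, and they have no common zero there. Indeed, $\bar c^2(\omega_+^2-\omega_-^2)=4i\tau w$, so a common zero would have $\tau=0$ or $w=0$. If $\tau=0$, then $a_1=0$ and $\eta=0$. If $w=0$, then $\omega_+=\omega_-=0$, so $\tau^2=-\bar c^2|\eta|^2$, while also $\tau^2=-a_1=-2\bar c^2|\eta|^2$. Both cases force $\zeta=0$.

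By compactness, the product of the two factors has modulus at least $c_0\gamma$. Since $\omega_+\omega_-+|\eta|^2$ is bounded, we conclude that $s\ge c_0\gamma\delta^2\ge c_0\delta^3$. Thus $m=3$ works in Lemma \ref{lower}, and $k=7$ satisfies \eqref{k} for $d=2,3$.

\emph{MHD and elastic fluids.} We use the usual non-conservative symmetrizable forms of these systems \cite{Tr,CHW18}, so (H1) holds. A current-vortex sheet satisfies \eqref{bc} with $p$ replaced by the total pressure $p+|H|^2/2$, and an elastic sheet satisfies \eqref{bc}. They also satisfy tangency conditions on the magnetic field or the deformation gradient. We drop these, which only enlarges the set of solutions and the set of growing modes.

At the planar state the field, or each column of the deformation gradient, is tangent to the front. So on each side the quadratic form of $A_d$ is $\pm2u_d\dot p$, where $\dot p$ is the perturbation of the (total) pressure. As above, $\ker A_d=\{\dot p^\pm=u_d^\pm=0\}$, and $\pm\dot p^\pm$ is a positive multiple of $u_d^\pm$ on $E^{\inc}$. This gives (H2). In the linearized equations for the other unknowns, every term apart from the transport term contains the velocity. Hence the space of velocities is admissible. Perturbing only the velocity does not affect the divergence and tangency constraints on the data. This proves (c).

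\emph{Shocks.} Let $\p_tU+\sum_j\p_jf_j(U)=0$ be a system of $n$ equations. Subtracting a multiple of $U$ from $f_d$, we bring the planar shock to rest. The Rankine--Hugoniot conditions are
\[
\p_t\varphi\,[U]+\sum_{j<d}\p_j\varphi\,[f_j(U)]-[f_d(U)]=0 .
\]
Multiplying by a smooth invertible matrix that maps $[U]$ to $e_0$, we obtain \eqref{P} with $q=n-1$. For a Lax shock, $A_d$ is invertible and $\dim E^{\inc}=n-1$. The last condition in (H2) says that $[\bar U]$ and the eigenvectors of the waves leaving the shock span $\R^n$. This is Majda's one-dimensional condition \cite{Majda}, and (d) follows. \qed

\begin{Remark}\label{endpoint}
For periodic perturbations of \eqref{euler} with $d=2$, nonexistence extends to the endpoint $|\bar v|=\sqrt2\,\bar c$. Take a sheet with a slightly smaller velocity $\tilde v$ for $|x_2|<3$, and join it smoothly to the given state in $3<|x_2|<4$. Add a small $v\in X^\infty$ such that $(v,0)$ is not solvable at the sheet $\tilde v$. The resulting datum is arbitrarily close to the given sheet in $C^\infty$ on each side. The proof of Lemma \ref{cut} uses the equations only in a slab. Applied in $1<z<3$, it would turn a piecewise $H^7$ solution with this datum into an $H^7$-solution at the sheet $\tilde v$ with datum $(v,0)$. So there is none.
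\end{Remark}

\end{document}
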